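# Almost every quintic in $\mathbf P^3(\mathbf C)$ is hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every surface of degree $d\ge5$ in $\mathbf P^3$ is hyperbolic, and we compute the Hausdorff dimension of the set of smooth exceptions. In particular, hyperbolic quintics exist.

A surface in $\mathbf P^3$ is *hyperbolic* when it receives no *entire curve*, that is, no nonconstant holomorphic map from $\mathbf C$. Kobayashi's conjecture predicts this for a general surface of degree at least $5$. Following McQuillan [17], Demailly–El Goul [8] and Păun [18], it is now known in degree at least $15$ [16, 20, 6]. Examples reach lower degrees: Duval [9] constructed a hyperbolic sextic, and Ciliberto–Zaidenberg [3] treated every degree $\ge6$. Recently Guo, Hou and Xie [13] showed that, for $n$ very large, the non-hyperbolic hypersurfaces of degree $d\ge 2n-2$ in $\mathbf P^n$ have real Hausdorff codimension $2(d-2n+3)$. They announce almost-everywhere hyperbolicity in these degrees for $n\geq13$. To our knowledge, no hyperbolic quintic surface was known. We prove the following.

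**Theorem.** *Let $d\ge5$. Among the smooth surfaces of degree $d$ in $\mathbf P^3$, those which are not hyperbolic form a closed set of real Hausdorff codimension exactly $2(d-3)$. In particular, the surfaces in a dense open set of full measure are hyperbolic, and there exist hyperbolic quintics.*

The degree is optimal, since no surface of degree $\le4$ is hyperbolic. The codimension is that of the surfaces containing a line. The theorem falls short of the Zariski form of the conjecture: for $5\le d\le14$ we do not prove that the exceptions lie in an algebraic hypersurface, or in countably many.

The proof opposes two facts. An entire curve cannot follow too many first-order variations of the equation with polynomial growth. Yet for most equations it must do so. For algebraic curves this is the method of Clemens [4], Xu [21] and Voisin [19]. The idea of applying it to entire curves, in order to bound a Hausdorff dimension, is due to Guo, Hou and Xie [13]. They vary polynomial discs with more and more coefficients, which costs an exponential factor. The new point here is that an entire curve on a surface solves an algebraic differential equation. Its osculating algebraic curves therefore depend on a fixed number of parameters, and Sard's lemma costs only a polynomial factor.

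There are three main ingredients. The first is Brody's lemma [2]:

*a non-hyperbolic surface contains an entire curve with bounded derivative, and a limit of non-hyperbolic surfaces is not hyperbolic.*

The second is the theorem of Green and Griffiths [12] (see also [7]):

*a smooth projective surface of general type carries a nonzero jet differential, with values in the dual of an ample line bundle, and this differential vanishes on every entire curve.*

The third is effective quantifier elimination, together with the Milnor–Thom bound [1, Chapters 7 and 14]:

*a set defined over $\mathbf R$ by a first-order formula of fixed shape, in a fixed number of variables, with polynomials of degree $\le\beta$ ($\beta\geq2$), is semialgebraic and has at most $\beta^C$ connected components. The exponent $C$ does not depend on the coefficients.*

Let $S_j$ be the space of forms of degree $j$ on $\mathbf C^4$. Put $N=\dim S_d$ and $k=d-4\ge1$, and write $\mathbf D_R$ for the disc $|z|<R$. Let $F\in S_d$ define a smooth surface $X$, so that $|dF(x)|$ is comparable to $|x|^{d-1}$. We use the same letter $f$ for an entire curve in $X$ and for a holomorphic lift to $\mathbf C^4\setminus\{0\}$. We call $f$ *admissible* if

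- $|f\wedge f'|\le|f|^2$;
- $f$ lies in no plane;
- $f$ is not rational, that is, some $f_i/f_j$ is not a rational function of $z$.

Put $[p,t]=\det(p,t,\cdot,\cdot)$ and $[p,t,\xi]=\det(p,t,\xi,\cdot)$. If a covector $\alpha$ kills $p$ and $t$, then $[p,t,\xi]\wedge\alpha=-\alpha(\xi)[p,t]$. So if $f+\varepsilon\xi$ lies on $F+\varepsilon G=0$ to first order, then $h=[f,f',\xi]$ satisfies
$$h\wedge dF(f)=G(f)\,[f,f'].\tag{1}$$
A *field* for $G\in S_d$ is a holomorphic solution $h:\mathbf C\to(\mathbf C^4)^*$ of (1). When the lift is multiplied by a unit, $h$ is multiplied by the cube of that unit. The field is *tame* if $|h|\le C(1+|z|)^A|f|^3$ for some $C,A$.

For admissible $f$, let $B(f)\subset S_d$ be the vector space of those $G$ which have a tame field. It contains $\ell\,\partial_uF$ for all $\ell\in S_1$ and $u\in\mathbf C^4$, with field $-\ell(f)[f,f',u]$. Hence it has no base point.

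Our first statement is algebraic in nature. The use of kernel bundles and moving lines comes from Voisin [19] and Coskun–Riedl [5], and the use of regularity from Green [10].

**Rigidity.** *If $f$ is admissible, then $B(f)$ has codimension at least $d-3$ in $S_d$.*

Suppose that $B=B(f)$ has codimension $c\le k$. We will show that $f(z)$ lies on a line $\Lambda(z)$ depending rationally on $z$. This is absurd. If $\Lambda(z)\subset X$ for all $z$, then $\Lambda$ is constant, because $X$ has finitely many lines, and $f$ lies in a plane. Otherwise $\Lambda(z)\cap X$ is generically finite, so $f$ is algebraic over $\mathbf C(z)$, hence rational.

Let $\sigma=\sum P_i\otimes G_i\in S_j\otimes B$ be a syzygy, meaning $\sum P_iG_i=0$. Let $h_i$ be a tame field for $G_i$. By (1),
$$\sum P_i(f)h_i=a\,dF(f),\qquad |a|\le C(1+|z|)^A|f|^{j-k},$$
with $a$ entire. For $j\le k$, Liouville's theorem shows that
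$$a\,P(f)\ \text{ is a polynomial in } z\text{ for every }P\in S_{k-j}.\tag{2}$$
The same reasoning applies, with $j=0$, to the difference of two tame fields for one $G$. All the $af_i^k$ are then polynomials, so $a=0$ since $f$ is not rational. Thus the tame field $h_G$ is unique and linear in $G$, and $a=a_\sigma$ is linear in $\sigma$.

If $G\in B$ vanishes at $f(z)$, write $h_G(z)=\gamma_z(G)\,dF(f(z))$. Then
$$a_\sigma(z)=\gamma_z\Big(\sum P_i(f(z))G_i\Big).$$
At a point where $f\wedge f'\ne0$, choose $u\in\ker dF(f(z))$ independent of $f(z)$ and $f'(z)$. Then
$$\gamma_z(\ell\,\partial_uF)\ne0\quad\text{whenever }\ell(f(z))\ne0.\tag{3}$$

*First case: $B\supset\ell S_{d-1}$ for some linear form $\ell\neq0$.* Choose $z$ as in (3). The form $\partial_uF$ vanishes at $f(z)$, so it is a sum of forms $(f_i(z)x_j-f_j(z)x_i)P$ with $P\in S_{d-2}$. Hence, for some $P$, the functions $a_{ij}$ attached to the syzygies
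$$x_i\otimes x_j\ell P-x_j\otimes x_i\ell P$$
are not all zero. They form a bivector $a$ with $f\wedge a=0$. By (2), $f_0^{k-1}a$ is polynomial in $z$. It defines the required line.

*Second case: there is no such $\ell$.* We use the theorems of Macaulay and Gotzmann [11] in this form: if a subspace $V\subset S_j$ has no base point and has codimension $c'$, with $0<c'\le j$, then $VS_1$ has codimension at most $c'-1$ in $S_{j+1}$.

Let $M$ be the kernel of $B\otimes\mathcal O\to\mathcal O(d)$ on $\mathbf P^3$, and put $E=M(k)$. We have
$$H^1(M(j))=S_{d+j}/BS_j,\qquad H^2(M(j))=0,\qquad H^3(M(j))=0\ \ (j\ge-3).$$
In particular $\dim H^1(E(-1))\le1$. We claim that multiplication by any three independent linear forms gives a surjection
$$H^1(E(-2))\longrightarrow H^1(E(-1))^3.\tag{4}$$
Otherwise $BS_{k-1}$ is the kernel of a nonzero functional $\varphi$, and $\varphi(\ell S_{d+k-2})=0$ for some $\ell\neq0$. The space $B'=\{G\in S_d:\varphi(GS_{k-1})=0\}$ contains $B$ and $\ell S_{d-1}$. Since $B'S_{k-1}\ne S_{d+k-1}$, its codimension is at least $k$. So $B'=B$, and we are in the first case.

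Let $I_x$ be the ideal sheaf of a point. Its Koszul resolution shows that a vector bundle $\mathcal E$ has $H^1(\mathcal E\otimes I_x)=0$, and so is generated by its sections at $x$, provided that $H^3(\mathcal E(-3))=0$ and the two Koszul maps
$$H^1(\mathcal E(-2))^3\to H^1(\mathcal E(-1))^3,\qquad H^2(\mathcal E(-3))\to H^2(\mathcal E(-2))^3$$
are onto. This holds for $E$: the first map is onto by (4), and $H^2(E(-2))=0$. So $E$ is globally generated.

Let $K$ be the kernel of $H^0(E)\otimes\mathcal O\to E$. Then $H^1(K)=0$, $H^2(K(j))=H^1(E(j))$ and $H^3(K(-2))=0$. The criterion therefore applies to $K(1)$, the second map now being (4). So $K(1)$ is globally generated too.

The sections of $E$ are the syzygies of degree $k$. By (2), the functional $\mu_z:\sigma\mapsto a_\sigma(z)$ on $H^0(E)$ is polynomial in $z$. It is nonzero for general $z$, by (3) and global generation. A section of $K(1)$ is a tensor $\sum\ell_i\otimes\sigma_i$ with $\sum\ell_i\sigma_i=0$. The equations
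$$\sum\mu_z(\sigma_i)\,\ell_i(x)=0,$$
one for each such section, define a linear subspace $\Pi$ containing $f(z)$. Along $\Pi$ the functional $\mu_z$ kills the fibres of $K$, so it gives a nonzero section of $E^*|_\Pi$. But the sequence
$$0\to\mathcal O(-d-k)\to B^*\otimes\mathcal O(-k)\to E^*\to0$$
shows that $H^0(\Pi,E^*)=0$ if $\dim\Pi\ge2$. Hence two of the equations are independent over $\mathbf C(z)$, and they define the required line. $\square$

Next we need a way to deform algebraic curves with uniform bounds. Let $m\ge N$. For $y\in\mathbf C^m$, let $F_y\in S_d$ be the form whose coefficients are the first $N$ coordinates of $y$. Let $y\mapsto s_y\in S_n$ be a polynomial map. Suppose that its degree and $n$ are at most $\beta$, where $\beta\ge2$.

Let $T_y$ be the set of pairs $(p,t)\in\mathbf C^4\times\mathbf C^4$ such that $F_y(p)=s_y(p)=0$ and the differentials $dF_y,ds_y$ at $p$ are independent and kill $t$. For $v\in\mathbf C^m$ and $(p,t)\in T_y$, put
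$$H_v(p,t)=[p,t,\xi],\quad\text{where}\quad dF_y(\xi)=-F_v(p),\quad ds_y(\xi)=-(\partial_vs)_y(p).$$
This does not depend on the choice of $\xi$. It is linear in $v$ and holomorphic in $(p,t)$. It satisfies
$$H_v(p,t)\wedge dF_y(p)=F_v(p)[p,t],\qquad H_v(\kappa p,\kappa t+\kappa'p)=\kappa^3H_v(p,t).\tag{5}$$

Fix $0<\eta<1$. A *test* at $y$ is a quadruple $\tau=(p,t,q,u)$ of vectors of norm $\le2$, with $(p,t),(q,u)\in T_y$, $|p-q|\le\eta$ and $|t-u|\le\eta$. Put
$$L_\tau(v)=\Big(H_v(p,t),\ \frac{H_v(p,t)-H_v(q,u)}{\eta}\Big).$$
The following is a variant of Yomdin's quantitative Sard theorem. The counting of cubes at the end of the proof is Vitushkin's. See [22] for both.

**A Sard lemma.** *Let $1\le b\le N$ and $M_0,\lambda\ge1$. There is a set $\Sigma\subset S_d$, covered by at most $\beta^C\lambda^{2b-2}$ cubes of side $1/\lambda$, with the following property. If $|y|\le M_0$ and $F_y\notin\Sigma$, there are $v_1,\dots,v_b\in\mathbf C^m$ such that the $F_{v_i}$ are orthonormal and $|L_\tau(v_i)|\le C\lambda$ for every test $\tau$ at $y$. The constant $C$ depends only on $d,m,M_0$.*

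Given tests $\tau_1,\dots,\tau_m$ at $y$, consider the Hermitian form
$$Q(v)=|v|^2+\sum_j|L_{\tau_j}(v)|^2.$$
Call $(y,\tau_1,\dots,\tau_m)$ *bad* if $|y|\le M_0$ and there are no $v_1,\dots,v_b$ with the $F_{v_i}$ orthonormal and $Q(v_i)\le\lambda^2$. Let $\Sigma$ be the set of the $F_y$ coming from bad tuples. These sets are bounded, and they are defined by formulas of fixed shape and degree $O(\beta)$.

Suppose $|y|\le M_0$ and $F_y\notin\Sigma$, and take finitely many tests at $y$. Among the coordinates of $\mathbf C^m$ and the components of their maps $L_\tau$, choose $m$ linear forms whose determinant has the largest modulus. By Cramer's rule, all the others are combinations of these with coefficients of modulus $\le1$. The chosen forms involve at most $m$ tests. So we obtain $v_1,\dots,v_b$, of norm $\le\lambda$, satisfying the conclusion for our finite set of tests. Compactness gives it for all tests.

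It remains to cover $\Sigma$. Let $\pi:S_d=\mathbf R^{2N}\to\mathbf R^i$ be a coordinate projection. We claim that
$$\operatorname{vol}\pi(\Sigma)\le\beta^C\lambda^{2b-2-i}.\tag{6}$$
This is clear for $i\le2b-2$, so assume $i>2b-2$.

For $\theta\in\pi(\Sigma)$, choose a bad tuple with $\pi(F_y)=\theta$. We choose its real coordinates one at a time, taking the minimum of the available set or, failing that, the midpoint of its first interval. This choice is again given by a formula of fixed shape. In particular it is $C^1$ on an open subset of $\pi(\Sigma)$ of full measure. Consider the bounded map
$$\Phi(\theta)=\big(y,\ (p_j)_j,\ ((p_j-q_j)/\eta)_j\big).$$
Denote by a dot the derivative in a direction $\dot\theta$. Differentiating the equations of $p_j$ and $q_j$ gives
$$H_{\dot y}(p_j,t_j)=[p_j,t_j,\dot p_j],\qquad H_{\dot y}(q_j,u_j)=[q_j,u_j,\dot q_j].$$
It follows that $Q(\dot y)\le C|\dot\Phi|^2$, with $C$ independent of $\eta$.

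On the other hand, the tuple is bad. So the $b$-th smallest eigenvalue of the Hermitian form $G\mapsto\min\{Q(v):F_v=G\}$ exceeds $\lambda^2$. Hence there is a complex subspace $V\subset S_d$ of dimension $b-1$ with
$$Q(v)\ge\lambda^2\operatorname{dist}(F_v,V)^2.$$
If $\dot\theta$ is orthogonal to $\pi(V)$, then $\operatorname{dist}(F_{\dot y},V)\ge|\dot\theta|$, because $\pi(F_{\dot y})=\dot\theta$. Thus $d\Phi$ expands a subspace of dimension at least $i-2b+2$ by a factor $\lambda/C$. The graph of $\Phi$ therefore has $i$-dimensional volume at least $(\lambda/C)^{i-2b+2}\operatorname{vol}\pi(\Sigma)$.

But this graph is bounded, and each fibre of each of its coordinate projections to $\mathbf R^i$ has at most $\beta^C$ isolated points. By the area formula its volume is at most $\beta^C$, after enlarging $C$. This proves (6).

Now take a grid of mesh $1/\lambda$. In each closed cube meeting $\Sigma$, choose a face of least dimension meeting $\Sigma$. The relative interior of this face contains a whole connected component of the intersection of $\Sigma$ with the affine span of the face. That span is a fibre of some $\pi$ over a grid point of $\pi(\Sigma)$, and the intersection has at most $\beta^C$ components. Averaged over translations of the grid, the number of grid points in $\pi(\Sigma)$ is $\lambda^i\operatorname{vol}\pi(\Sigma)$. Each face belongs to at most $2^{2N}$ cubes, so (6) gives the result. $\square$

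The last tool turns a bound on a large disc into a bound independent of the disc.

**A maximum principle.** *Let $f$ be admissible and $A>0$. There are $C,A'$ with the following property. If $R\geq1$, and $h$ is holomorphic near $\overline{\mathbf D}_R$ and satisfies there*
$$|h|\le R^A|f|^3,\qquad|h\wedge dF(f)|\le A|f|^{d+2},$$
*then $|h|\le C(1+|z|)^{A'}|f|^3$ on $\mathbf D_R$.*

The functions $\psi_j=|\partial_jF|^2/|dF|^2$ are smooth on $\mathbf P^3$ and have sum $1$. Where $\psi_j(f)\ge1/8$, put
$$\alpha_j=|f|^k\,h_j/\partial_jF(f).$$
The hypotheses give $|\alpha_j|\le CR^A$, $|\alpha_j-\alpha_l|\le C$ and $|h|\le C(1+|\alpha_j|)|f|^3$.

Put $\omega=\Delta\log|f|$. It is positive off a discrete set, and it has infinite integral because $f$ is not rational. Fix $\varepsilon>0$ with $\varepsilon\Delta(\psi_j\circ f)\ge-\omega/3$ for all $j$. Let $U$ be the logarithmic potential of the restriction of $\omega/3$ to a fixed disc. If that disc is large enough, then $U=A'\log(1+|z|)+O(1)$ with $A'\ge A$. The functions
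$$u_j=\log|\alpha_j|+\varepsilon\psi_j(f)-U$$
satisfy $\Delta u_j\ge\omega/3$, so they have no finite local maximum.

Consider the maximum of $u_j(z)$ over the pairs $(z,j)$ with $|z|\le R$ and $\psi_j(f(z))\ge1/8$. It is attained where $|z|=R$ or where $\psi_j(f)=1/8$. In the first case $u_j\le C$ by the choice of $U$. In the second, some $l$ has $\psi_l(f)\ge1/4$, and $u_l\le u_j$ forces $|\alpha_l|\le e^{-\varepsilon/8}|\alpha_j|$. Then $|\alpha_j|\le C$, and again $u_j\le C$. So $|\alpha_j|\le Ce^U$ throughout. $\square$

The theorem reduces to the following counterpart of rigidity.

**Lemma.** *Let $1\le b\le N$. The forms $F$ whose surface is smooth and contains an admissible curve with $\dim B(f)<b$ form a set of Hausdorff dimension at most $2b-2$.*

Let us first deduce the theorem. Closedness comes from Brody's lemma. The smooth surfaces containing a line form a nonempty subvariety of complex codimension $(d+1)-4=d-3$. So the real codimension is at most $2(d-3)$.

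Conversely, let $X$ be smooth and not hyperbolic. It contains an entire curve $f$ with bounded derivative. If $f$ is rational, replace it by $f\circ\exp$. After rescaling $z$, either $f$ is admissible or it lies in a plane.

If $f$ is admissible, rigidity and the lemma, with $b=N-d+4$, place $F$ in a set of real codimension at least $2(d-3)$.

If $f$ lies in a plane, then $X$ contains an irreducible plane curve of some degree $n\le d$ and of geometric genus $\le1$. The case $n=1$ was counted above. For $n\ge2$, such curves depend on at most $3n$ parameters in a given plane [15], and each imposes $n(2d-n+3)/2$ linear conditions on $F$. The complex codimension is therefore at least
$$\frac{n(2d-n-3)}2-3.$$
This is concave in $n$, and it is at least $d-3$ for $n=2$ and for $n=d$, since $d\geq5$. The theorem follows.

**Construction of the fields.**

It remains to prove the lemma. Let $f$ be admissible in $X=\{F=0\}$. We approximate $f$ by algebraic curves, deform these by the Sard lemma, and carry the deformations back to $f$.

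A general line through a point of $X$ meets $X$ in $d$ distinct points. So, after one of countably many unitary changes of coordinates, we may assume that $F(0,0,0,1)\ne0$ and that the discriminant $\delta_F(x_0,x_1,x_2)$ of $F$ with respect to $x_3$ does not vanish identically on $f$. Countable unions do not affect the dimension bound.

*The differential equation.* Put $x=f_1/f_0$ and $w=f_2/f_0$. Let $\partial=d/dx$, acting on meromorphic functions of $z$. On the part of $X$ where $x_0\delta_F\ne0$, the Green–Griffiths differential is a nonzero polynomial in the derivatives of $x$ and $w$, with regular coefficients. Rewrite it as a polynomial in $x',\dots,x^{(l)}$ and $\partial w,\dots,\partial^lw$.

It vanishes on $f\circ\phi$ for every polynomial $\phi$. Varying $\phi$ makes $x',\dots,x^{(l)}$ arbitrary at a general point, and leaves the $\partial^jw$ unchanged. So each coefficient with respect to $x',\dots,x^{(l)}$ vanishes along $f$. Consequently $x,w,\partial w,\dots,\partial^lw$ are algebraically dependent over $\mathbf C$.

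Take a relation $P(x,w,\dots,\partial^lw)=0$ of least order, then of least degree in its last variable. The derivative $P_l$ in that variable does not vanish identically along $f$. Let $y_1(z),\dots,y_m(z)$ be the list consisting of

- the coefficients of $F$, followed by those of $P$;
- the functions $x,w,\dots,\partial^lw$;
- the function $1/P_l$.

Differentiating the relation shows that $\partial y_i=Y_i(y_1,\dots,y_m)$ for polynomials $Y_i$ with rational coefficients.

Let $I$ be the ideal of polynomial relations over $\mathbf Q$ among the functions $y_i(z)$. Avoiding a countable set, move the origin to a point where the $y_i$ are holomorphic, $f_0x'\neq0$, and no polynomial over $\mathbf Q$ outside $I$ vanishes at $(y_i)$. From now on $y$ denotes the point $(y_i(0))\in\mathbf C^m$, so that $F_y=F$. Choose an integer $M_0\ge|y|$.

The *type* of $f$ consists of $m$, $M_0$, the $Y_i$, the ideal $I$, and the places of $x$ and $w$ in the list. There are only countably many types, so we may fix one.

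*Osculating curves.* Let $R$ be a large integer and $\nu=R^6$. Let $n\ge1$ be the least integer for which some nonzero polynomial $s(x,w)$ of degree $\le n$ vanishes along $f$ to order at least $n\nu$ at $z=0$. Counting coefficients gives $n\le2\nu$. Any such $s$ has degree $n$ and is irreducible, since otherwise it, or one of its factors, would contradict minimality.

The vanishing conditions are $\partial^j(s(x,w))(0)=0$ for $j<n\nu$. They form a linear system of size $O(\nu^2)$. Its entries are polynomials in $y$ over $\mathbf Q$, of degree $O(\nu^2)$. Whether a minor vanishes at $y$ depends only on $I$. So $n$ depends only on $R$ and the type. Cramer's rule provides a polynomial map $y\mapsto s_y$, of degree $O(\nu^4)$ and also depending only on $R$ and the type, whose value at our point is a nonzero solution. We regard $s_y$ as a form of degree $n$ in $x_0,x_1,x_2$.

Fix $\alpha>2b-2$. Apply the Sard lemma to this map, with
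$$\eta=e^{-R^5},\qquad\lambda=R^a.$$
It gives a set $\Sigma_R$ covered by $R^C\lambda^{2b-2}$ cubes of side $1/\lambda$, with $C$ independent of $a$. Choose $a$ so large that $\sum_R R^C\lambda^{2b-2-\alpha}<\infty$. The forms lying in infinitely many $\Sigma_R$ then have $\alpha$-dimensional Hausdorff measure zero.

It therefore suffices to prove that $\dim B(f)\ge b$ when $F\notin\Sigma_R$ for all large $R$. Below, $R$ is large, and constants may depend on $f$ and $a$ but not on $R$.

*Following the osculating curve.* Choose the lift on $\mathbf D_{8R}$ so that $|f|=1$ on the boundary. Since $0\le\Delta\log|f|\le2$, we have
$$e^{-32R^2}\le|f|\le1\ \text{ on }\mathbf D_{8R},\qquad|f'|\le1\ \text{ on }\mathbf D_{2R}.\tag{7}$$
Tile the plane by closed squares of side $\rho=e^{-R^4}$. Call a square *good* if near it there is a holomorphic map $g$ with $(g,g')\in T_y$ and
$$|g-f|+|g'-f'|\le\eta^2.$$
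We claim that all but $CR^{14}$ of the squares meeting $\mathbf D_{R+2}$ are good.

Let $s$ be a multiple of $s_y$ whose maximum modulus on the unit sphere of $\mathbf C^3$ is $1$. For the proof of the claim, change $x_0,x_1,x_2$ unitarily so that $s(0,0,1)=1$. By (7) and Schwarz's lemma,
$$|s(f)|\le4^{-n\nu}\quad\text{on }\mathbf D_{2R}.$$
For $|(x_0,x_1)|\le1$, Cauchy's estimate on $|x_2|=n$ bounds the coefficient of $x_2^{n-j}$ in $s$ by $2n^j$. So the roots $W$ of $s(x_0,x_1,\cdot)$ satisfy $|W|\le4n$, and the roots of $F(x_0,x_1,W,\cdot)$ are $O(n)$.

The irreducible form $s$ does not divide $\delta_F$. Indeed $s(f)$ vanishes to order at least $\nu$ at $0$, whereas $\delta_F(f)\not\equiv0$. Hence
$$\delta(x_0,x_1)=\operatorname{Disc}_{x_2}(s)\operatorname{Res}_{x_2}(s,\delta_F)$$
is a nonzero binary form of degree $O(R^{12})$. Where $\delta\neq0$, all the roots above are simple.

Since $f$ lies in no plane, there is $c>0$ such that every unit linear form $\ell$ satisfies $|\ell(f)|\ge c|f|$ somewhere on the closed unit disc. By (7) and Jensen's formula, $\ell(f)$ has $O(R^2)$ zeros in $\mathbf D_{2R}$. So $\delta(f_0,f_1)$ has $O(R^{14})$ zeros there. Discard the squares whose centre is within $8\rho$ of one of these zeros. We show that the others are good.

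We use an elementary fact. Suppose that $n$ functions, holomorphic near a closed disc and bounded by $\Lambda\ge1$, have product bounded by $\varepsilon^n$, where $\varepsilon\le1$. Then one of them is bounded by $\Lambda\varepsilon^{1/3}$ on the concentric disc of half the radius. Indeed, for one of them, say $\chi$, the nonpositive subharmonic function $\log|\chi/\Lambda|$ has boundary mean at most $\log\varepsilon$. The Poisson kernel is at least $1/3$ on the smaller disc.

On the disc of radius $8\rho$ about the centre of a remaining square, the roots $W_i$ of $s(f_0,f_1,\cdot)$ are holomorphic, and $\prod(f_2-W_i)=s(f)$. So one root $W$ satisfies $|f_2-W|\le Cn4^{-\nu/3}$ on the disc of radius $4\rho$. Since $F(f)=0$, it follows that
$$|F(f_0,f_1,W,f_3)|\le Cn^d4^{-\nu/3}.$$
Apply the same fact to the $d$ roots of $F(f_0,f_1,W,\cdot)$. One of them, $W^*$, is such that $g=(f_0,f_1,W,W^*)$ satisfies $|g-f|\le e^{-cR^6}$ on the disc of radius $2\rho$, for some constant $c>0$. Cauchy's estimate then bounds $g'-f'$ near the square. Finally, $(g,g')\in T_y$ because the roots are simple. This proves the claim.

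*Gluing.* Let $v$ be one of the $b$ vectors given by the Sard lemma, and put $G=F_v$. Define $\varphi=H_v(g,g')$ on each good square, and $\varphi=0$ on the others. It is holomorphic on each square.

At a point of a good square put $\kappa=\langle f',f\rangle/|f|^2$. The two vectors of $(f,f'-\kappa f)/|f|$ have norm $\le1$. By (7), the pair $(g,g'-\kappa g)/|f|\in T_y$ lies within $\eta/2$ of this pair. Thus one good square, or two good squares at a common point, provide a test. By (5) and the Sard lemma,
$$|\varphi|\le C\lambda|f|^3,$$
and the jump of $\varphi$ across an edge between good squares is at most $C\lambda\eta$.

So on $\Omega=\mathbf D_{R+2}$ the distribution $\bar\partial\varphi$ is a measure carried by the edges, of total mass at most
$$CR^2\rho^{-1}\lambda\eta+CR^{14}\rho\lambda\le\rho^{1/2}.$$
Its Cauchy transform $\varphi_1$ has norm at most $\rho^{1/3}$ in $L^1(\Omega)$, and $h=\varphi-\varphi_1$ is holomorphic on $\Omega$.

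By (7), $|f|$ varies by a factor at most $2$ on discs of radius $e^{-R^3}$ in $\Omega$. The mean value property on such discs gives
$$|h|\le C\lambda|f|^3\quad\text{on }\overline{\mathbf D}_R.\tag{8}$$

Consider the holomorphic map $h\wedge dF(f)-G(f)[f,f']$. With $\varphi$ in place of $h$, it is $O(\lambda\eta^2)$ on good squares, by (5). It is $O(1)$ on the other squares, whose total area is $O(R^{14}\rho^2)$. Its norm in $L^1(\Omega)$ is therefore $O(\rho^{1/3})$. The mean value property and (7) give
$$\big|h\wedge dF(f)-G(f)[f,f']\big|\le e^{-R^3}|f|^{d+2}\quad\text{on }\overline{\mathbf D}_R.\tag{9}$$

The estimates (8) and (9) are invariant under a change of lift, so we return to a fixed lift on $\mathbf C$. Since $\lambda=R^a$, the maximum principle applies. It gives $|h|\le C(1+|z|)^{A'}|f|^3$ on $\mathbf D_R$, with $C$ and $A'$ independent of $R$.

Let $R\to\infty$. Along a subsequence, the $b$ orthonormal forms $G$ converge. By Montel's theorem, after a further extraction, so do the corresponding maps $h$. By (9) the limits satisfy (1), and they are tame. Hence $\dim B(f)\ge b$. $\square$
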